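# The integral period monodromy of strata of abelian and quadratic differentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calderon and Salter computed the monodromy action on relative periods for non-hyperelliptic components of strata of abelian differentials of genus at least 5. We remove the genus hypothesis. We also solve the same problem, in every genus, for all non-hyperelliptic components of strata of quadratic differentials with at most simple poles. For every component, hyperelliptic or not, the monodromy group contains an explicit level-two subgroup. In particular, all "minus" Rauzy–Veech groups are arithmetic. Finally, we extend the Calderon–Salter theorem on framed mapping class groups to non-orientable line fields.

## 1. Introduction

### Setting

Let $\mathcal C$ be a connected component of a stratum of one of two kinds:

- holomorphic abelian differentials of genus $g\ge2$;
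- quadratic differentials of genus $g\ge0$ that have at most simple poles and are not squares.

Fix a surface $X$ in $\mathcal C$. Let $Z$ be its set of $n$ zeros and poles (no regular points are marked), and put $\Sigma=X\setminus Z$. We call $\mathcal C$ *hyperelliptic* if each of its members has a holomorphic involution, with quotient $\mathbb P^1$, that preserves the quadratic differential or the square of the abelian differential.

Period coordinates on $\mathcal C$ take values in $V\otimes\mathbb C$, where $V$ is the following lattice with an alternating form. In the abelian case,
$$V=H_1(\Sigma;\mathbb Z)=H^1(X,Z;\mathbb Z),\qquad (x,y)=x\cdot y .$$
In the quadratic case, let $\hat X\to X$ be the orientation double cover, with involution $\sigma$, and let $\hat Z,\hat\Sigma$ be the preimages of $Z,\Sigma$. Then
$$V=\{x\in H_1(\hat\Sigma;\mathbb Z):\sigma x=-x\}=H^1_-(\hat X,\hat Z;\mathbb Z),\qquad (x,y)=\tfrac12\,x\cdot y .$$
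This form is integral by Lemma 2.1. In both cases $\omega$ denotes the abelian differential on $X$ or $\hat X$.

An orbifold loop in $\mathcal C$ determines a mapping class of $(X,Z)$, which in the quadratic case has two lifts to $(\hat X,\hat Z)$. Let $\operatorname{Mon}(\mathcal C)\le\operatorname{Aut}(V)$ be the group induced by those mapping classes that fix $Z$ pointwise or, in the quadratic case, by those lifts that fix $\hat Z$ pointwise. In the abelian case this is the group $\Gamma_{\widehat{\mathcal H}}$ of [CS1], acting on the dual lattice.

Let $\mathfrak B\subset\operatorname{End}(V)$ be the additive group generated by the maps $x\mapsto(x,u)v$ with $u,v\in V$. Following Janssen [Ja], define the groups of isometries
$$G=\{A\in\operatorname{Sp}(V):A-1\in\mathfrak B\},\qquad G(2)=\{A\in\operatorname{Sp}(V):A-1\in2\mathfrak B\}.$$
Equivalently, they consist of the isometries acting trivially on $V^*$ modulo the functionals $(\cdot,u)$, respectively $2(\cdot,u)$.

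Let $R$ be the radical of $V$. Since $\mathfrak B$ has finite index in $\operatorname{Hom}(V/R,V)$, both groups have finite index in the group of isometries fixing $R$ pointwise. If $V/R$ is unimodular, $G$ is that whole group, $\operatorname{Sp}(V/R)\ltimes\operatorname{Hom}(V/R,R)$.

In the abelian case, $G$ is the group $\operatorname{PAut}(H_1(X,Z;\mathbb Z))$ of [CS1]. The horizontal framing $\phi$ gives Johnson's quadratic form $Q$ on $V/2V$ [Jo]. It satisfies $Q(x+y)=Q(x)+Q(y)+(x,y)$, and its value on a simple closed curve is the winding number plus one. The crossed homomorphism $\Theta_\phi$ of [CS1] is $A\mapsto Q\circ A-Q$. Thus $\ker\Theta_\phi$ is the stabilizer $G[Q]$ of $Q$ in $G$.

### Previous results

*Abelian differentials.* Calderon and Salter showed that the framed mapping class group has image $\ker\Theta_\phi$ for $g\ge2$ [CS1, Theorems A and C]. They deduced that $\operatorname{Mon}(\mathcal C)=\ker\Theta_\phi$ for non-hyperelliptic $\mathcal C$ of genus $g\ge5$ [CS1, Theorem B]. The bound comes from their computation of the topological monodromy [CS2], and it is still the bound recorded in the 2026 survey [CY].

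Gutiérrez-Romo [GR1] computed the action on absolute homology, and the action on relative homology for $\mathcal H(2g-2)$ and $\mathcal H(g-1,g-1)$. Avila, Matheus and Yoccoz [AMY] treated the hyperelliptic components. Presentations of the fundamental groups of some individual strata of low genus are also known; see for example [LM].

*Quadratic differentials.* The best general result I know of is Zariski density. It is due to Filip [Fi] and Eskin–Filip–Wright [EFW] for monodromy groups, and to Bell, Delecroix, Gadre, Gutiérrez-Romo and Schleimer [BDGGS] for Rauzy–Veech groups.

Finite index on the absolute anti-invariant homology was known in special cases. Gutiérrez-Romo [GR2] proved it for $g\ge1$ when there are at least three singularities, exactly two of them of odd order. In genus zero it follows from A'Campo [AC]. For simple zeros on a fixed curve, the monodromy is that of the $SL_2$ Hitchin fibration, computed by Copeland, Baraglia–Schaposnik and Baraglia; see [Ba].

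### New results

**Theorem 1.**

**(a)** For every component $\mathcal C$, we have $G(2)\le\operatorname{Mon}(\mathcal C)\le G$.

**(b)** If $\mathcal C$ is a non-hyperelliptic component of abelian differentials, of any genus, then $\operatorname{Mon}(\mathcal C)=G[Q]=\ker\Theta_\phi$. This group is generated by the twists in $2g+n-1$ cylinders of a single surface.

**(c)** If $\mathcal C$ is a component of quadratic differentials that is non-hyperelliptic or has genus zero, then $\operatorname{Mon}(\mathcal C)=G$. For $g\ge1$ this group is generated by cylinder twists.

Part (b) extends [CS1, Theorem B] to its full range $g\ge3$. Part (c) shows that there is no spin constraint for quadratic differentials. It includes the exceptional components in genera 3 and 4. For hyperelliptic components of positive genus we claim only (a).

**Corollary 2.** For every component of quadratic differentials, the monodromy group on $H_1^-(\hat X;\mathbb Z)$ and the minus Rauzy–Veech group have finite index in $\operatorname{Sp}(H_1^-(\hat X;\mathbb Z))$.

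The next theorem is the counterpart of [CS1, Theorems A and C] for line fields.

**Theorem 3.** Let $\Sigma$ be a compact connected oriented surface of genus $g\ge2$ with nonempty boundary, and let $\eta$ be any non-orientable line field on it. Define $V$ and $G$ using the orientation cover $\hat\Sigma$ of $\eta$. Consider the mapping classes that preserve $\eta$ up to homotopy. Their lifts that preserve each boundary component of $\hat\Sigma$ induce exactly the group $G$. The same holds if homotopies are required to be relative to the boundary.

The proofs use neither [CS2] nor the classification of components. We find explicit cylinders on one-cylinder surfaces and apply a theorem of Janssen on vanishing lattices, as Beauville [Be] and Baraglia [Ba] did in other monodromy problems. What remains is a question mod 2. We show that if the group is smaller than claimed, then the cylinder diagram has a hyperelliptic symmetry. One-cylinder diagrams, and the device of deleting letters from them, come from [KZ, La, Zo].

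## 2. The period lattice

Write $\bar V=V/2V$ and $T_v(x)=x+(x,v)v$. In the quadratic case, let $\pi:\hat\Sigma\to\Sigma$ be the cover and $\chi:H_1(\Sigma;\mathbb F_2)\to\mathbb F_2$ its character. This section applies equally to the setting of Theorem 3.

**Lemma 2.1.** In the quadratic case, $V=(1-\sigma)H_1(\hat\Sigma;\mathbb Z)$ and the form on $V$ is integral. The rule $y-\sigma y\mapsto\pi_*y$ identifies $\bar V$ isometrically with $\ker\chi$.

*Proof.* Retract $\Sigma$ onto a wedge of circles $e$, and let $e'$ be the lift of $e$ starting at a fixed lift of the vertex. The chains $e'-\sigma e'$ form a basis of the anti-invariant chains. The chain $\sum n_e(e'-\sigma e')$ is a cycle exactly when $\sum_{\chi(e)=1}n_e=0$. So $V$ is generated by
$$(1-\sigma)e'\quad(\chi(e)=0),\qquad\quad(1-\sigma)(e'-f')\quad(\chi(e)=\chi(f)=1).\tag{1}$$
This proves the first assertion.

The lattice $V$ is saturated in the anti-invariant chains. Hence $e'-\sigma e'\mapsto e$ embeds $\bar V$ in $H_1(\Sigma;\mathbb F_2)$. This map sends $y-\sigma y$ to $\pi_*y$, so its image is $\ker\chi$. Finally,
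$$(y-\sigma y,\,z-\sigma z)=y\cdot z-y\cdot\sigma z\equiv\pi_*y\cdot\pi_*z\pmod 2.\qquad\blacksquare$$

A simple closed curve $\gamma\subset\Sigma$ with $\chi(\gamma)=0$ has a class $\gamma'-\sigma\gamma'\in V$, defined up to sign, where $\gamma'$ is a lift. In the abelian case we use the ordinary homology class. We denote a curve and its class by the same letter. Two such curves that cross exactly once have pairing $\pm1$.

The Dehn twist about $\gamma$, lifted in the quadratic case to the product of the twists about $\gamma'$ and $\sigma\gamma'$, acts on $V$ by $T_\gamma^{\pm1}$. If $\gamma$ is a closed regular geodesic, shearing its cylinder gives a loop in $\mathcal C$, so $T_\gamma\in\operatorname{Mon}(\mathcal C)$.

**Lemma 2.2.** An orientation-preserving homeomorphism of $\hat X$ that commutes with $\sigma$ and fixes $\hat Z$ pointwise acts on $V$ by an element of $G$. Thus $\operatorname{Mon}(\mathcal C)\le G$. In the abelian case $\operatorname{Mon}(\mathcal C)\le G[Q]$.

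*Proof.* Let $f$ be such a homeomorphism. Since $V$ is a direct summand of $H_1(\hat\Sigma;\mathbb Z)$, any $\lambda\in V^*$ is given by intersection with some $\xi\in H_1(\hat X,\hat Z;\mathbb Z)$. The class $f^{-1}\xi-\xi$ has zero boundary, so it is represented by a cycle $y$ in $\hat\Sigma$. For $x\in V$,
$$\lambda(fx)-\lambda(x)=x\cdot y=(x,\,y-\sigma y).$$
Hence $f$ acts by an element of $G$. The abelian case is the same argument without $\sigma$. There the monodromy also preserves the framing, and hence $Q$. ∎

## 3. Groups generated by transvections

In this section $V$ is any lattice with an integral alternating form, possibly degenerate.

**Janssen's theorem** [Ja, Theorem 2.5]. *Suppose $\Delta\subset V$ generates $V$, is a single orbit of the group $\langle T_\delta:\delta\in\Delta\rangle$, and contains two vectors with pairing $1$. Then this group contains $G(2)$.*

Janssen writes $\operatorname{Sp}^\#V$ and $\operatorname{Sp}_2^\#V$ for $G$ and $G(2)$.

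Call $S\subset V$ a *connected generating set* if $S$ generates $V$, $|S|\ge2$, and the graph joining $s,s'$ when $(s,s')=\pm1$ is connected. **Throughout this section, $\Gamma\le G$ contains $T_s$ for all $s$ in a connected generating set $S$.**

If $(s,s')=\pm1$, then $T_s$ and $T_{s'}$ induce all of $SL_2(\mathbb Z)$ on $\langle s,s'\rangle$. So $S$ lies in one orbit of $\langle T_s:s\in S\rangle$, and Janssen's theorem gives
$$G(2)\le\Gamma.\tag{2}$$

The group $\mathfrak B$ is stable under composition with isometries on either side. Hence two isometries lie in the same coset of $G(2)$ exactly when their difference lies in $2\mathfrak B$. In particular, whether $T_v\in\Gamma$ depends only on $v$ mod 2. Put
$$D=\{v\bmod2:T_v\in\Gamma\}\subset\bar V,\qquad\Delta=D\setminus\operatorname{Rad}\bar V.$$
These sets are $\Gamma$-invariant, so
$$x,y\in D,\ (x,y)=1\quad\Longrightarrow\quad x+y\in\Delta.\tag{3}$$
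The set $\Delta$ spans $\bar V$. It is connected under the relation $(x,y)=1$, since each of its elements pairs nontrivially with some element of $S$.

**Lemma 3.1.**

(i) Let $x,y,z\in\bar V$ be pairwise orthogonal. If six of the vectors $x,\ y,\ z,\ x+y,\ x+z,\ y+z,\ x+y+z$ lie in $D$, so does the seventh.

(ii) If $D=\bar V$, then $\Gamma=G$.

*Proof.* Let $M$ be the Gram matrix. Then $\mathfrak B=\{BM:B\text{ integral}\}$ and $T_w=1-ww^{\mathsf T}M$. If the vectors $w_k$ have even pairwise products, then
$$\textstyle\prod_kT_{w_k}=1+BM\quad\text{with}\quad B\equiv\sum_kw_kw_k^{\mathsf T}\pmod2.\tag{4}$$
For lifts of the seven vectors in (i), this sum vanishes mod 2. The product therefore lies in $G(2)$, which proves (i).

For (ii), write $V=V'\oplus R$. Every element of $G$ is a product of an element of the corresponding group for $V'$ and of maps
$$T_{u+r}T_u^{-1}:x\mapsto x+(x,u)r,\qquad r\in R.\tag{5}$$
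So we may assume that $M$ is invertible over $\mathbb Q$.

An element $A=1+BM$ of $G$ fixes $\operatorname{Rad}\bar V$ pointwise. Every isometry of $\bar V$ with this property is a product of transvections. Indeed, transvections generate $\operatorname{Sp}(\bar V/\operatorname{Rad}\bar V)$, and the kernel is generated by the mod 2 analogues of (5). So we may assume that $BM\equiv0\pmod 2$.

The identity $AM^{-1}A^{\mathsf T}=M^{-1}$ reads $B-B^{\mathsf T}=BMB^{\mathsf T}$. Thus $B$ mod 2 is a symmetric tensor in $\operatorname{Rad}\bar V\otimes\operatorname{Rad}\bar V$. It is therefore a sum $\sum w_kw_k^{\mathsf T}$ with each $w_k$ radical mod 2. By (4), $A\in G(2)\prod T_{w_k}\subset\Gamma$. ∎

The next lemma and Proposition 3.3 are versions of the $E_6$ criterion in the classification of vanishing lattices over $\mathbb F_2$ [Ja]. We include proofs. The *rank* of a subspace $W\subset\bar V$ means $\dim W/\operatorname{Rad}W$.

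**Lemma 3.2.** Consider either of the following cases.

1. $\Omega=\bar V$ and $\rho=4$.
2. $\Omega=Q^{-1}(1)\supset\Delta$ for a quadratic refinement $Q$ of the form, and $\rho=6$.

Call a subspace $W$ *full* if $(\Omega\cap W)\setminus\operatorname{Rad}W\subset\Delta$. If some subspace of rank at least $\rho$ is full, then $\bar V$ is full.

*Proof.* Let $W\ne\bar V$ be full of rank at least $\rho$. As $\Delta$ is connected, spans $\bar V$ and meets $W$, there is $\delta\in\Delta\setminus W$ with $(\delta,W)\neq0$. It suffices to show that $W+\langle\delta\rangle$ is full.

We use the following count. Let $L$ be an affine subspace of codimension at most 2 in a coset of $W$. Then
$$|L\cap\Omega|>2\,|\operatorname{Rad}W|.\tag{6}$$
In case 1, the left side is at least $|W|/4$ and the right side is at most $|W|/8$. In case 2, the direction of $L$ contains a hyperbolic plane, and $Q$ is nonconstant on every translate of that plane. So the left side is at least $|W|/16$, while the right side is at most $|W|/32$.

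Let $v'\in(\delta+W)\cap\Omega$ with $(v',W)\ne0$. We first find $v\in\Delta\cap(\delta+W)$ with $(v,W)\ne0$ and $v+v'\notin\operatorname{Rad}W$. If $v=\delta$ fails, use (6) to pick $y\in(\Omega\cap W)\setminus\operatorname{Rad}W$ with $(\delta,y)=1$, and take $v=\delta+y$.

The functionals $(v,\cdot)$ and $(v',\cdot)$ are now independent on $W$. By (6), there is $x\in(\delta+W)\cap\Omega$ with
$$(v,x)=(v',x)=1,\qquad x+v,\ x+v'\notin\operatorname{Rad}W.$$
Both $x+v$ and $x+v'$ lie in $\Omega\cap W$, and hence in $\Delta$. Applying (3) twice gives $x\in\Delta$ and then $v'\in\Delta$.

It remains to consider $w\in\Omega\cap\operatorname{Rad}W$ with $(\delta,w)=1$. We have just shown that $\delta+w\in\Delta$, so $w\in\Delta$ by (3). ∎

**Proposition 3.3.** Suppose that $V/R$ is unimodular and that $\Gamma\le G[Q]$ for a quadratic refinement $Q$. Suppose there are $h,x_1,x_2,x_3\in\Delta$ such that, for all $i\ne j$,
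$$(h,x_i)=1,\qquad(x_i,x_j)=0,\qquad x_i+x_j\notin\operatorname{Rad}\bar V.$$
Then $\Gamma=G[Q]$.

*Proof.* Since $\Gamma$ preserves $Q$, we have $\Delta\subset\Omega=Q^{-1}(1)$. Put
$$P=\langle x_1+x_2,\ x_1+x_3\rangle,\qquad W_0=\langle h,x_1\rangle\oplus P.$$
The plane $P$ is the radical of $W_0$. The form $Q$ vanishes on $P$, and $P\cap\operatorname{Rad}\bar V=0$. Choose $\delta_1,\delta_2\in\Delta$ whose pairings with $P$ form a basis of $P^*$. Then $W=W_0+\langle\delta_1,\delta_2\rangle$ is nondegenerate of dimension 6. We show that $W$ is full.

On $W_0$, the map $T_{x_1}T_{x_i}$ is $y\mapsto y+(y,x_1)(x_1+x_i)$. Hence $h+P\subset\Delta$. Applying $T_h$ and $T_{x_1}$ shows that all twelve vectors of $W_0\setminus P$ lie in $\Delta$.

Let $\delta\in(\Delta\cap W)\setminus W_0$. It pairs nontrivially with $P$, so exactly eight vectors of $\delta+W_0$ lie in $\Omega$. All eight lie in $\Delta$ by (3). They are:

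- $\delta$ itself;
- the six vectors $\delta+x$ with $x\in W_0\setminus P$ and $(\delta,x)=1$;
- the vector $\delta+p=(\delta+x)+(x+p)$, where $x$ is as above and $p$ is the nonzero vector of $P$ orthogonal to $\delta$.

For $\delta=\delta_1$ we have $(\delta_2,p)=1$, so one of $\delta_1$ and $\delta_1+p$ pairs nontrivially with $\delta_2$. Thus all three nontrivial cosets of $W_0$ in $W$ meet $\Delta$, and $W$ is full. By Lemma 3.2, $\Delta=\Omega\setminus\bar R$, where $\bar R=R/2R=\operatorname{Rad}\bar V$.

Since $V/R$ is unimodular, $G(2)$ is the kernel of the action of $G$ on $\bar V$. So it remains to see that the $T_v$ with $v\in\Delta$ generate all isometries of $(\bar V,Q)$ that fix $\bar R$ pointwise.

First consider the action on $\bar V/\bar R$. If $Q|_{\bar R}=0$, these transvections generate its orthogonal group, by Dieudonné's theorem that an orthogonal group over $\mathbb F_2$ of even dimension at least 6 is generated by its transvections [Ta, Chapter 11]. Otherwise every nonzero vector of $\bar V/\bar R$ lifts to $\Delta$, and they generate its symplectic group.

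The isometries acting trivially on $\bar V/\bar R$ and on $\bar R$ form the group $\operatorname{Hom}(\bar V/\bar R,\ker Q|_{\bar R})$. It is generated by the maps $T_{v+r}T_v$ with $v\in\Delta$ and $r\in\ker Q|_{\bar R}$, because $\Delta$ spans $\bar V$. ∎

For the quadratic case we need a different criterion. Fix $h\in\Delta$ and put $U=h^\perp/\langle h\rangle$, with its induced form. Call a class in $U$ **free** if both of its representatives lie in $D$.

**Proposition 3.4.** If some free class lies outside $\operatorname{Rad}U$, or if the free classes span $U$, then $\Gamma=G$.

*Proof.* Choose $c\in\Delta$ with $(h,c)=1$. Put $H=\langle h,c\rangle$ and identify $U$ with $H^\perp$. Applying $T_h$ and $T_c$ shows that $u\in U$ is free exactly when $u+H\subset D$. By Lemma 3.1(ii), it suffices to prove that $D=\bar V$.

Suppose $u$ is free and not radical. Choose $\delta=x+u'\in\Delta$ with $x\in H$, $u'\in U$ and $(u,u')=1$. By (3), $u+u'=\delta+(x+u)$ lies in $D$, and then so does $u'$. Adding these two vectors to the elements of $u+H$ and using (3) again gives $H\oplus\langle u,u'\rangle\subset D$. By Lemma 3.2, $D$ contains every non-radical vector. For radical $r$, Lemma 3.1(i) applied to $h,u,r$ gives $r\in D$.

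In the remaining case the free classes are radical and span $U$. Let $u,u'$ be free. The map $T_{h+u}T_h$ sends $c+u'$ to $c+u+u'$. Hence $x+u+u'\in D$ for every nonzero $x\in H$. Lemma 3.1(i) applied to $h,u,u'$ gives $u+u'\in D$. So the free classes form a subspace, and $D=\bar V$. ∎

## 4. One-cylinder surfaces

Every component $\mathcal C$ contains a surface whose horizontal foliation consists of a single cylinder together with its boundary saddle connections [KZ, La]; see also [Zo]. Normalize its height to 1, and let $h$ be its core curve.

Label the horizontal saddle connections by letters. Reading the top and bottom of the cylinder from left to right gives two cyclic words. They form the *diagram* $\Pi=[\,\text{top}\mid\text{bottom}\,]$. Each letter occurs twice, and there are three kinds:

- *straight letters* $i,j,l,\dots$ occur once in each word and are glued by translation;
- *top letters* $a,a',\dots$ occur twice on top and are glued by a half-turn;
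- *bottom letters* $b,\dots$ occur twice on the bottom and are glued by a half-turn.

A surface with diagram $\Pi$ is specified by a twist $t\in\mathbb R$ and positive lengths satisfying $\sum_a\ell_a=\sum_b\ell_b$. In the abelian case all letters are straight, and there are $2g+n-2$ of them. In the quadratic case there are both top and bottom letters.

No point of $Z$ has cone angle $2\pi$. Therefore:

> **(∗)** No pair $ij$ of straight letters is consecutive, in this order, in both words. No word contains both consecutive pairs $aa'$ and $a'a$ as disjoint subwords, for distinct letters $a,a'$.

The parameter space is convex. We use it to identify all these surfaces up to isotopy, and we take one of them as the base point $X$. A **$\Pi$-curve** is a curve that is a closed regular geodesic for some value of the parameters. The set of $\Pi$-curves is invariant under the twist about $h$. Their transvections lie in $\operatorname{Mon}(\mathcal C)$.

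Setting some lengths equal to zero, subject to the length equation, gives a surface whose diagram is a *subdiagram*, obtained by deleting letters. Its punctured surface is identified with the complement in $\Sigma$ of the deleted saddle connections. Subdiagrams need not satisfy (∗).

**Lemma 4.1.** On a surface given by a subdiagram, any closed vertical trajectory that avoids the vertices is a $\Pi$-curve.

*Proof.* Suppose the trajectory crosses the cylinder $N$ times. Move the parameters slightly into the interior of the parameter space of $\Pi$. For small $s$, a nearby trajectory in direction $(s,1)$ crosses the same sequence of sides. It returns to its initial side with the same direction, displaced by $\epsilon+Ns$, where $\epsilon$ tends to zero with the perturbation. Take $s=-\epsilon/N$. ∎

Pairing with the horizontal saddle connections defines a map
$$\mathbf x:V\to\mathbb Z^{\text{letters}}.$$
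In the quadratic case we use a lift of each saddle connection, oriented so that its period is positive. The two lifts give the same value on anti-invariant classes.

A class in the kernel of $\mathbf x$ is supported in the open cylinder, or in its two lifts. So $\ker\mathbf x=\mathbb Zh$. The two boundary circles of a lifted cylinder are homologous, so the image of $\mathbf x$ lies in
$$\Lambda=\Big\{x:\ \sum_ax_a=\sum_bx_b\Big\}.$$
Writing $E_e$ for the coordinate vectors, $\Lambda$ is generated by the $E_i$ and the $E_a+E_b$. For a non-horizontal closed geodesic all crossings count with the same sign, so $\mathbf x$ is, up to sign, its vector of crossing numbers.

We use three kinds of $\Pi$-curves.

- The segment across the cylinder joining the midpoints of the two copies of $i$ gives a closed geodesic $c_i$, for every value of the parameters. It crosses $h$ once, and $\mathbf x(c_i)=E_i$.
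- Build $[aa\mid bb]$ from two unit squares. Their vertical midlines form a curve $d_{ab}$ with $\mathbf x(d_{ab})=E_a+E_b$ and $(d_{ab},h)=\pm2$.
- Build $[iaa\mid bbi]$ from three unit squares, aligned as written. Their midlines form one curve $e_{iab}$, which visits the squares in the order $1,3,2$. It has $\mathbf x(e_{iab})=E_i+E_a+E_b$.

In the last picture, consider the segment running to the right from the right half of the bottom of square 3 to the corresponding point on top of square 1. It crosses only the midline of square 1. So, after twisting about $h$, we may assume that $e_{iab}$ crosses $c_i$ exactly once.

The curves $h,c_i,d_{ab}$ therefore generate $V$. Moreover:

**Lemma 4.2.** If $\Pi$ has a straight letter, then the curves $h,c_i,e_{iab}$ form a connected generating set of $V$. ∎

**Lemma 4.3.** If $g\ge1$, then $\mathcal C$ contains a one-cylinder surface with a straight letter.

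*Proof.* A straight letter exists exactly when the core curve is nonseparating. Suppose that $\Pi$ has none. The curves $h$ and $d_{ab}$ span $\ker\chi$, whose image in $H_1(X;\mathbb F_2)$ is nonzero. So some $d=d_{ab}$ is nonseparating.

Choose parameters for which $d$ is a geodesic, and triangulate this surface by saddle connections. The twist about $h$ is affine. Its $N$th power therefore takes $d$ to a nonseparating closed geodesic $\gamma_N$, of class $d\pm2Nh$.

In $V\otimes\mathbb R$ we have $\operatorname{Im}\omega=\pm h$. With suitable signs, then, $\gamma_N/2N\to\operatorname{Im}\omega$. For large $N$, the periods $\operatorname{Re}\omega+\sqrt{-1}\,\gamma_N/2N$ define a surface $Y\in\mathcal C$ with the same triangulation.

Rescale $Y$ vertically by $2N$. The height of each edge is now its number of crossings with $\gamma_N$. The horizontal leaves at integer heights cut $Y$ into cylinders of height 1. The core curves of these cylinders form a multicurve with the same normal coordinates as $\gamma_N$, so this multicurve is isotopic to $\gamma_N$. Thus $Y$ has one horizontal cylinder, and its core is nonseparating. ∎

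For $g\ge1$ we assume from now on that $\Pi$ has a straight letter. Lemmas 2.2 and 4.2, together with (2), prove **Theorem 1(a) for $g\ge1$**.

Write $I^{\mathrm{rev}}$ for the reverse of a word $I$.

**Lemma 4.4.** Suppose that $\Pi$ is $[\,I\mid I^{\mathrm{rev}}\,]$ or $[\,I\,a\,J\,a\mid I^{\mathrm{rev}}\,b\,J^{\mathrm{rev}}\,b\,]$, where $I,J$ are words in straight letters and $J$ may be empty. Then $\mathcal C$ is hyperelliptic.

*Proof.* In the second case the length equation gives $\ell_a=\ell_b$. So, for all parameters, there is a half-turn $\tau$ of the cylinder that exchanges the two copies of each straight letter and exchanges $a$ with $b$. It respects the gluings.

The quotient of the cylinder by $\tau$ is a disc. The quotient surface is obtained from this disc by folding each straight side in half and gluing the two sides labelled $a$. These identifications are unlinked, so the quotient is a sphere.

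The involution $\tau$, or a suitable lift of it, negates $\operatorname{Re}\omega$ for all parameters. These classes fill an open subset of $V\otimes\mathbb R$, since the lengths fill an open subset of $\Lambda\otimes\mathbb R$ and twisting adds multiples of $h$. So $\tau$ acts on $V$ by $-1$, and it persists on a neighbourhood in period coordinates. The hyperelliptic locus is a closed subvariety and $\mathcal C$ is irreducible, so $\mathcal C$ is hyperelliptic. ∎

Finally, we record some intersection numbers in $U=h^\perp/\langle h\rangle$. This space is spanned by the classes $c_i+c_j$ and $d_{ab}$. For distinct straight letters, put
$$\varepsilon(i,j,l)=(c_i+c_j,\,c_i+c_l)=(c_i,c_j)+(c_j,c_l)+(c_l,c_i)\in\mathbb F_2.$$
This number is $0$ if $i,j,l$ have the same cyclic order in both words, and $1$ otherwise. Indeed, the three arcs can be drawn disjointly in the first case and with one crossing in the second.

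Call distinct straight letters $i,j$ **twins** if $\varepsilon(i,j,l)=0$ for all other straight letters $l$. Equivalently, the same straight letters lie between $i$ and $j$, reading rightwards from $i$, in both words. If $c_i+c_j\in\operatorname{Rad}U$, then $i$ and $j$ are twins.

## 5. Abelian differentials: proof of Theorem 1(b)

Let $\Gamma$ be generated by the $2g+n-1$ transvections $T_h$ and $T_{c_i}$. Then $\Gamma\le\operatorname{Mon}(\mathcal C)\le G[Q]$, and Section 3 applies by Lemma 4.2.

We claim that there are three letters $i,j,l$, no two of them twins, with $\varepsilon(i,j,l)=0$.

Suppose first that there are no twins. By Lemma 4.4, the bottom word is not the reverse of the top word. So some triple has the same cyclic order in both words, and this triple works.

Suppose instead that $i$ has a twin $i'$. By (∗), two letters at distance one or two in the top word are never twins. Let $j$ and $l$ be the two neighbours of $i$ on top. They differ from $i'$, and they lie on opposite arcs between $i$ and $i'$. They lie on the corresponding arcs of the bottom word, so $\varepsilon(i,j,l)=0$. No two of $i,j,l$ are twins, since the three are consecutive on top. This proves the claim.

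In $\bar V$, put
$$x_1=c_i,\qquad x_2=c_j+(c_i,c_j)h,\qquad x_3=c_l+(c_i,c_l)h.$$
These vectors lie in $\Delta$ by (3), and each pairs to $1$ with $h$. They are pairwise orthogonal because $\varepsilon(i,j,l)=0$. Their pairwise sums are not radical, because no two of the letters are twins. Proposition 3.3 gives $\Gamma=G[Q]$. ∎

## 6. Quadratic differentials: proof of Theorem 1(c)

### Positive genus

Let $\Gamma\le\operatorname{Mon}(\mathcal C)$ be generated by the transvections of all $\Pi$-curves. Section 3 applies by Lemma 4.2. We assume that $\Gamma\ne G$ and prove that $\mathcal C$ is hyperelliptic.

Let $F\subset U$ be the span of the free classes. By Proposition 3.4,
$$F\subset\operatorname{Rad}U\qquad\text{and}\qquad F\ne U.\tag{7}$$

**Step 1. Three sources of free classes.** We show the following.

- **(F1)** Every $d_{ab}$ lies in $F$.
- **(F2)** If $[ijaa\mid ijbb]$ is a subdiagram, then $c_i+c_j\in F$.
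- **(F3)** If $[ijaaa'a'\mid jibb]$ is a subdiagram, then $c_i+c_j\in F$.

Build each subdiagram from a row of unit squares. In (F3), give $b$ length 2 and subdivide $bb$ as $pqqp$. The table lists two positions of the bottom word, differing by a shift of one square. In each position the vertical midlines form a single closed curve. Starting upwards in square 1, it visits the squares in the order shown.

| Top | Bottom | Order | Shifted bottom | Order |
|---|---|---|---|---|
| $a\,a$ | $b\,b$ | 1, 2 | $b\,b$ | 1, 2 |
| $i\,j\,a\,a$ | $b\,i\,j\,b$ | 1, 2, 3, 4 | $b\,b\,i\,j$ | 1, 3, 4, 2 |
| $i\,j\,a\,a\,a'a'$ | $q\,p\,j\,i\,p\,q$ | 1, 4, 3, 2, 5, 6 | $q\,q\,p\,j\,i\,p$ | 1, 5, 6, 3, 4, 2 |

By Lemma 4.1, the two curves in each row are $\Pi$-curves. Both cross $h$ an even number of times. Drawn on the first surface, the second curve joins the top midpoint of each square to the bottom midpoint of the adjacent square, always on the same side. The sum of the two curves mod 2 is therefore a zigzag going once around the cylinder, which is homologous to $h$.

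So the two curves are the two representatives of a free class. Their crossing numbers identify these classes as
$$d_{ab},\qquad c_i+c_j+d_{ab},\qquad c_i+c_j+d_{ab}+d_{a'b}.$$
This proves (F1)–(F3).

**Step 2. The position of the top and bottom letters.** Let $\alpha_a$ be a closed curve formed by an arc, near the top of the cylinder, that joins the two copies of $a$. Define $\beta_b$ similarly near the bottom. In $H_1(\Sigma;\mathbb F_2)$ we have $d_{ab}\equiv\alpha_a+\beta_b$ modulo $h$, and $\alpha_a\cdot\beta_b=0$. By (F1) and (7),
$$0=(d_{ab},d_{a'b})=\alpha_a\cdot\alpha_{a'},$$
$$0=(d_{ab},c_i+c_j)=\alpha_a\cdot(c_i+c_j)+\beta_b\cdot(c_i+c_j).$$
The first equation says that no two top letters interlace. By symmetry, no two bottom letters interlace.

The second says that the copies of $a$ separate $i$ from $j$ on top exactly when the copies of $b$ separate them on the bottom. So all top and bottom letters divide the straight letters into the same two sets, one of which may be empty.

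**Step 3. There is only one top letter and only one bottom letter.** Suppose first that both sets are nonempty. By Step 2, the top word is $I\,a_1\cdots a_m\,J\,a_m\cdots a_1$, with $I,J$ words in straight letters. By (∗), $m=1$.

Suppose instead that one set is empty. Then the two copies of each top letter bound an interval containing no straight letter. Any two of these intervals are nested or disjoint.

Since $F\ne U$, (F1) shows that there are straight letters $i,j$ with $c_i+c_j\notin F$. Fix a bottom letter $b$, and name $i,j$ so that the bottom word restricts to $jibb$. By (F2), the top word cannot restrict to $jiaa$. It therefore restricts to $ijaa$ for every top letter $a$.

If two top letters bounded disjoint intervals, we would obtain the subdiagram in (F3), a contradiction. So all the intervals are nested, and the top letters form a consecutive block $a_1\cdots a_ma_m\cdots a_1$. Again $m=1$ by (∗).

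Rotating the cylinder by $\pi$ gives the same conclusion for the bottom letters. Hence
$$\Pi=[\,I\,a\,J\,a\mid I'\,b\,J'\,b\,],$$
where $I',J'$ are rearrangements of the words $I,J$ of straight letters, and $J$ may be empty.

**Step 4. The rearrangements are reversals.** Suppose that $I'\ne I^{\mathrm{rev}}$. Then some consecutive pair $ij$ of $I$ appears in the same order in $I'$. By (F2) and (7), $c_i+c_j\in\operatorname{Rad}U$, so $i$ and $j$ are twins. They are then consecutive in $I'$ as well, contradicting (∗).

Thus $I'=I^{\mathrm{rev}}$, and likewise $J'=J^{\mathrm{rev}}$. By Lemma 4.4, $\mathcal C$ is hyperelliptic. This proves (c) for $g\ge1$.

### Genus zero

The singularities can be placed arbitrarily on $\mathbb P^1$, so every pure mapping class of $(X,Z)$ comes from a loop in $\mathcal C$. There are at least four branch points, and $\sigma=-1$ on $H_1(\hat X;\mathbb Z)$.

By Lemma 2.1, the map $V\to H_1(\hat X;\mathbb Z)$ has image $2H_1(\hat X;\mathbb Z)$. Its kernel is $R$. A basis of $R$ consists of the classes $r_z-\sigma r_z$, where $z$ runs over the singularities of even order and $r_z$ encircles a chosen lift $\hat z$. The form on $V$ takes only even values. So $G$ acts on $V/R\cong H_1(\hat X;\mathbb Z)$ through the level-two congruence subgroup.

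By A'Campo [AC], that congruence subgroup is generated by the lifts of twists about curves enclosing two branch points. These lifts give elements of $\operatorname{Mon}(\mathcal C)$.

The elements of $G$ acting trivially on $V/R$ are generated by the maps
$$x\mapsto x+(x,\,y-\sigma y)(r_z-\sigma r_z),\qquad y\in H_1(\hat\Sigma;\mathbb Z).$$
Such a map, or its inverse, is induced by pushing $z$ along the projection of a loop based at $\hat z$ that is homologous to $y$ in $\hat X$. Hence $\operatorname{Mon}(\mathcal C)=G$. This completes the proof of Theorem 1. ∎

### Proof of Corollary 2

By Lemma 2.1, $V/R=(1-\sigma)H_1(\hat X;\mathbb Z)$, which has finite index in $H_1^-(\hat X;\mathbb Z)$. The image of $G(2)$ has finite index in $\operatorname{Sp}(V/R)$. So Theorem 1(a) gives the assertion for the monodromy group. The minus Rauzy–Veech group has finite index in this monodromy group by [BDGGS]. ∎

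## 7. Line fields: proof of Theorem 3

Measure winding numbers $w$ relative to $\eta$ in half-turns, so that $w\equiv\chi\pmod2$. If $w(\gamma)=0$, then $\eta$ can be homotoped to be tangent to the parallel copies of $\gamma$ in an annulus. So the twist about $\gamma$ preserves $\eta$ up to homotopy relative to the boundary. Let $\Gamma$ be generated by the transvections of the nonseparating curves with $w=0$. By Lemma 2.2, it suffices to prove that $\Gamma=G$.

**Step 1. We have $T_\gamma\in\Gamma$ for every nonseparating curve $\gamma$ with $\chi(\gamma)=0$.** The curves crossing $\gamma$ exactly once span $H_1(\Sigma;\mathbb F_2)$. So one of them, $a$, has odd winding number.

The complement of $a\cup\gamma$ is connected and contains a one-holed torus. Form the band sum of $a$ with the boundary of this torus, starting from the left or the right side of $a$. The new curve still crosses $\gamma$ once. Its winding number differs from $w(a)$ by $4$ or $-4$ according to the side, by the Poincaré–Hopf theorem. This is the connect-sum move of [CS1, §5]. Repeating it, we arrange that $w(a)=\pm1$.

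The squared twist about $a$ changes the even number $w(\gamma)$ by $\pm2$. So some power of it takes $\gamma$ to a curve $\gamma_0$ with $w(\gamma_0)=0$. The squared twist lifts to the twist about the connected curve $\pi^{-1}(a)$. The class of this curve is $\sigma$-invariant, so it is orthogonal to $V$. Hence $\gamma_0$ and $\gamma$ have the same class in $V$, and $T_\gamma\in\Gamma$.

**Step 2. A connected generating set.** Since $g\ge2$, there are curves $h,c$ that cross once and have $\chi(h)=\chi(c)=0$. Write $\Sigma$ as the boundary connected sum of a neighbourhood of $h\cup c$ and a disc with bands, $\Sigma'$.

By (1), $V$ is generated by $h$, $c$ and the classes of certain simple closed curves $y\subset\Sigma'$. Each $y$ runs either once over a band with $\chi=0$, or once over each of two bands with $\chi=1$.

A band sum of $h$ with $y$, along an arc avoiding $c$, crosses $c$ once and has class $h\pm y$. Together with $h$ and $c$, these band sums form a connected generating set. Their transvections lie in $\Gamma$ by Step 1.

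**Step 3. Conclusion.** Suppose some $y$ is not radical mod 2. Then $y$ is nonseparating, so $T_y\in\Gamma$ by Step 1. Thus $y$ gives a non-radical free class, and Proposition 3.4 gives $\Gamma=G$.

Otherwise the form on $\bar V=\ker\chi$ has rank 2. This forces $g=2$ and forces $\chi$ to vanish on every boundary curve. The cover then extends to an unramified double cover of a closed surface of genus 2, so $V/R$ has rank 2. Each $y$ is orthogonal to $h$ and $c$, so it lies in $R$ and $T_y=1$. The classes $y$ are therefore free, and they span $U$. Proposition 3.4 again gives $\Gamma=G$. ∎

## References

- [AC] N. A'Campo, *Tresses, monodromie et le groupe symplectique*, Comment. Math. Helv. 54 (1979).
- [AMY] A. Avila, C. Matheus, J.-C. Yoccoz, *Zorich conjecture for hyperelliptic Rauzy–Veech groups*, arXiv:1606.01227.
- [Ba] D. Baraglia, *Monodromy of the $SL(n)$ and $GL(n)$ Hitchin fibrations*, arXiv:1612.01583.
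- [BDGGS] M. Bell, V. Delecroix, V. Gadre, R. Gutiérrez-Romo, S. Schleimer, *Diagonal flow detects topology of strata*, arXiv:2101.12197.
- [Be] A. Beauville, *Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections complètes*, Lecture Notes in Math. 1194 (1986).
- [CS1] A. Calderon, N. Salter, *Relative homological representations of framed mapping class groups*, arXiv:2002.02471.
- [CS2] A. Calderon, N. Salter, *Framed mapping class groups and the monodromy of strata of Abelian differentials*, arXiv:2002.02472.
- [CY] D. Chen, F. Yu, *An algebro-geometric perspective on the topology of moduli spaces of differentials*, arXiv:2601.13127.
- [EFW] A. Eskin, S. Filip, A. Wright, *The algebraic hull of the Kontsevich–Zorich cocycle*, Ann. of Math. 188 (2018).
- [Fi] S. Filip, *Zero Lyapunov exponents and monodromy of the Kontsevich–Zorich cocycle*, Duke Math. J. 166 (2017).
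- [GR1] R. Gutiérrez-Romo, *Classification of Rauzy–Veech groups: proof of the Zorich conjecture*, arXiv:1706.04923.
- [GR2] R. Gutiérrez-Romo, *Simplicity of the Lyapunov spectra of certain quadratic differentials*, arXiv:1711.02006.
- [Ja] W. A. M. Janssen, *Skew-symmetric vanishing lattices and their monodromy groups*, Math. Ann. 266 (1983), 115–133.
- [Jo] D. Johnson, *Spin structures and quadratic forms on surfaces*, J. London Math. Soc. 22 (1980).
- [KZ] M. Kontsevich, A. Zorich, *Connected components of the moduli spaces of Abelian differentials with prescribed singularities*, Invent. Math. 153 (2003).
- [La] E. Lanneau, *Connected components of the strata of the moduli spaces of quadratic differentials*, arXiv:math/0506136.
- [LM] E. Looijenga, G. Mondello, *The fine structure of the moduli space of abelian differentials in genus 3*, Geom. Dedicata 169 (2014).
- [Ta] D. E. Taylor, *The Geometry of the Classical Groups*, Heldermann, 1992.
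- [Zo] A. Zorich, *Explicit Jenkins–Strebel representatives of all strata of Abelian and quadratic differentials*, arXiv:1011.0395.
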